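\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp range of Fourier restriction for general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, with all endpoints, the $L^p\to L^q(d\mu)$ Fourier restriction
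estimates that follow from a ball condition and a Fourier decay condition on
$\mu$. When the codimension exceeds the rate of decay, the range is strictly
larger than the one given by the Stein--Tomas theorem of Bak and Seeger.
A single fractal measure shows that the new range is optimal.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

{\bf Fourier restriction.}
Fix $0<a<d$ and $0<b\le a/2$. We study probability measures $\mu$ on $\bbR^d$
such that, for some $A,B\ge1$,
\begin{align}
\mu(\cB)&\le A\rad(\cB)^a &&\text{for all balls $\cB$ with $\rad(\cB)\le 1$},\label{ball}\\
|\widehat\mu(x)|&\le B|x|^{-b} &&\text{for } |x|\ge1.\label{decay}
\end{align}
The question is for which $p,q\ge 1$ these two conditions imply
\begin{equation}\label{restr}
\|\widehat f\,\|_{L^q(d\mu)}\le C\|f\|_{L^p(\bbR^d)}
\end{equation}
for Schwartz functions $f$. The answer will depend only on the ratio
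$$\ka=\frac{d-a}{b}.$$

Let $p_\circ$ be the Stein--Tomas exponent, given by $p_\circ'=2+2\ka$.
Mockenhaupt \cite{mock} and Mitsis \cite{mitsis} adapted the argument of Tomas
\cite{tomas} to prove \eqref{restr} for $q=2$ and $p<p_\circ$. Bak and Seeger
\cite{BS} reached the endpoint, in the stronger form
$L^{p_\circ,2}\to L^2(d\mu)$. By interpolation, \eqref{restr} then holds for
$p\le p_\circ$ and $q\le p'/(1+\ka)$.

For $q=2$ the exponent $p_\circ$ is best possible. This was shown on the line
by Hambrook and {\L}aba \cite{HL} and Chen \cite{chen2}, and in all dimensions
by Fraser, Hambrook and Ryou \cite{FHR}. Larger $L^2$ ranges are known for
special measures, or under further hypotheses; see
\cite{chen1,CS,LW,CFO1,CFO2,li}. The counterexamples just mentioned are of Knapp
type. They show that the critical line $q=p'/(1+\ka)$ cannot be crossed, but
they do not say how far it can be followed into the region $p>p_\circ$, $q<2$.

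Define $p_*$ by
\begin{equation}\label{pstar}
p_*'=2+\ka+\dist(\ka,2\bbZ).
\end{equation}
Throughout, $n\ge0$ is the integer with $2n<\ka\le 2n+2$, so that
$$p_*'=\begin{cases}2+2\ka-2n&\text{if } 2n<\ka\le 2n+1,\\
2n+4&\text{if } 2n+1\le\ka\le 2n+2.\end{cases}$$

\begin{theorem}\label{main}
Let $\mu$ be a probability measure satisfying \eqref{ball} and \eqref{decay}.
Let $1<p\le p_*$, with $p<p_*$ if $\ka$ is an even integer, and let
$q=p'/(1+\ka)$. Then
\begin{equation}\label{mainest}
\int|\widehat f\,|^q\,d\mu\le C\,A^{\frac b{d-a+b}}B^{\frac{d-a}{d-a+b}}\,
\|f\|_{L^p(\bbR^d)}^q,
\end{equation}
where $C$ depends only on $d,a,b,p$. If $p<p_*$, or if $2n<\ka\le 2n+1$, then
$L^p$ may be replaced by the larger Lorentz space $L^{p,q}$.
\end{theorem}

We prove Theorem \ref{main} in \S\ref{possect}.

\medskip

\noindent{\it Remarks.}
(i) For $\ka\le1$ we have $p_*=p_\circ$, and the endpoint estimate is that of
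\cite[Theorem 1.1]{BS}. For every $\ka>1$ we have $p_*>p_\circ$; in fact
$p_*'\le 3+\ka$, whereas $p_\circ'=2+2\ka$. For example, if $d=1$ and
$a=2b=1/2$, the range $p\le 6/5$ becomes $p<4/3$.

(ii) Arclength measure on the circle has $\ka=2$, and Theorem \ref{main} gives
$p<4/3$, $q=p'/3$. Thus the full restriction theorem of Fefferman--Stein
\cite{feff} and Zygmund \cite{zyg} is a consequence of \eqref{ball} and
\eqref{decay} alone.

(iii) Some estimates with $p>p_\circ$ follow from known arguments. The
hypotheses imply $\widehat\mu\in L^s$ for $s>2+\ka$. If such an $s$ is an even
integer, the Hardy--Littlewood majorant property gives \eqref{restr} with $p'=s$
and $q=1$; see \cite{MT} and the theorem of Chen \cite{chen1} on convolution
powers. These estimates lie strictly off the critical line. Our proof also uses
positivity at even exponents, but uses it to run the Stein--Tomas argument with
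a weight built from the function being estimated.

(iv) We have not decided whether the Lorentz refinement holds at $p=p_*$ when
$2n+1<\ka<2n+2$.

\medskip

\noindent{\bf Sharpness of the range.}
Call a pair $(p,q)$ {\it admissible} if $1\le p\le p_*$ and
$1\le q\le p'/(1+\ka)$, with $p\ne p_*$ when $\ka$ is an even integer.
By Theorem \ref{main} and H\"older's inequality, \eqref{restr} holds for all
admissible pairs. No other pair can be added.

\begin{theorem}\label{sharp}
Let $0<a<d$ and $0<b\le a/2$. There is a probability measure $\mu$ satisfying
\eqref{ball} and \eqref{decay}, whose support is a compact set of Hausdorff
dimension $a$, such that \eqref{restr} holds only for admissible pairs.
\end{theorem}

The construction is carried out in \S\ref{negsect}.

\medskip

\noindent{\it Remarks.}
(i) If $b=a/2$, the support is a Salem set and $2+\ka=2d/a$. The analogue of
the restriction conjecture for such measures would be \eqref{restr} with $q=1$
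and $p'>2d/a$. By the two theorems, it follows from \eqref{ball} and
\eqref{decay} if and only if $d/a$ is an integer.

(ii) The parameters of the sphere in dimension $d\ge3$ give $\ka\le1$. Hence
some measure with the size and decay of surface measure satisfies no restriction
estimate beyond the Stein--Tomas exponent, even with $q=1$. The improvements for
the sphere that began with Bourgain \cite{bo} must use more than these two
properties.

(iii) The example comes from the cone over the moment curve in a finite field,
twisted by the quadratic character. For the cone in $\bbF^3$ this obstruction is
due to Mockenhaupt and Tao \cite{MT}. Finite field digit sets are used to build
Salem sets in \cite{LSX}. The device of refining one piece of a Cantor
construction at a time, each at its own scale, appears in the work of
Dobronravov \cite{dob}.

\section{Proof of Theorem \ref{main}}\label{possect}

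Put $M=AB^\ka$ and $Ef=\widehat{f\mu}$, where $f$ now denotes a function on the
support of $\mu$, with norms taken with respect to $\mu$. With $s=p'$ and $r=q'$,
the critical line is
\begin{equation}\label{line}
s/r=s-1-\ka .
\end{equation}
By duality, \eqref{mainest} is equivalent to $\|Ef\|_{L^s}\lc M^{1/s}\|f\|_r$,
and its Lorentz refinement to
\begin{equation}\label{ext}
\|Ef\|_{L^{s,r}(\bbR^d)}\lc M^{1/s}\|f\|_r .
\end{equation}
Since $s\ge2+\ka$ we have $r\le s$, so \eqref{ext} is the stronger statement.
We shall deduce these bounds from the following proposition.

\begin{proposition}\label{weighted}
(i) Let $\ga=2+2(\ka-2n)$, let $f_1$ be bounded, and let
$d\om=|Ef_1|^{2n}dx$. Then
$$\|Ef_2\|_{L^{\ga,2}(\om)}\lc\big(M\|f_1\|_\infty^{2n}\big)^{1/\ga}\|f_2\|_2 .$$

(ii) Let $l$ be an integer with $1<\ka<2l$, and let $|f_1|\le\one_U$. Then
$$\int|Ef_1|^{2l}|Ef_2|^2dx\lc M\mu(U)^{2l-\ka}\|f_2\|_2^2 .$$

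(iii) Let $\ka$ be an even integer, let $|f|\le \one_U$, and let
$0<\la<\alpha=\mu(U)$. Then
$$|\{|Ef|>\la\}|\lc M\la^{-2-\ka}\alpha\log(2\alpha/\la).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Normalize $\|f\|_r=1$. For $i\in\bbZ$ set
$$F_i=E\big[f\one_{\{|f|\le2^i\}}\big],\qquad
G_i=E\big[f\one_{\{|f|>2^{i-1}\}}\big],\qquad
e_i=\int_{|f|>2^{i-1}}|f|^2d\mu .$$
Then $F_{i-1}+G_i=Ef$. Moreover $F_i\to0$ as $i\to-\infty$ and $F_i\to Ef$ as
$i\to\infty$. If $|Ef(x)|>\la$, consider the least $i$ with $|F_i(x)|>\la/2$;
for this $i$ we also have $|G_i(x)|>\la/2$. Thus
\begin{equation}\label{stop}
\{|Ef|>\la\}\subset\bigcup_{i}\big\{\min(|F_i|,|G_i|)>\la/2\big\}.
\end{equation}
Summation of a geometric series shows that
\begin{equation}\label{geom}
\sum_i2^{i(r-2)}e_i\lc\|f\|_r^r=1\qquad\text{if } r>2 .
\end{equation}

{\it The case $2n<\ka\le2n+1$, $s=p_*'$.} Here $s=2n+\ga$ and
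$r=2s/\ga=2+4n/\ga$. If $n=0$, then \eqref{ext} is part (i) of the proposition.
Let $n\ge1$ and $d\om_i=|F_i|^{2n}dx$. By \eqref{stop},
$$\la^s|\{|Ef|>\la\}|\lc\sum_i\la^\ga\,\om_i\big(\{|G_i|>\la/2\}\big).$$
Raise this to the power $r/s=2/\ga\le1$ and integrate against $d\la/\la$.
Part (i) and \eqref{geom} give
$$\|Ef\|_{L^{s,r}}^r\lc\sum_i\|G_i\|_{L^{\ga,2}(\om_i)}^2
\lc M^{r/s}\sum_i2^{i(r-2)}e_i\lc M^{r/s}.$$

{\it The case $2n+1<\ka<2n+2$, $s=p_*'$.} Let $l=n+1$, so that $s=2l+2$.
By \eqref{line} we have $r>2$ and $2l-r(2l-\ka)=r-2$. The set where
$2^{j-1}<|f|\le2^j$ has $\mu$-measure $O(2^{-jr})$. Hence part (ii) and the
triangle inequality in $L^{2l}(|G_i|^2dx)$ yield
$$\int|F_i|^{2l}|G_i|^2dx\lc Me_i\Big(\sum_{j\le i}2^{j(r-2)/(2l)}\Big)^{2l}
\lc M2^{i(r-2)}e_i .$$
By \eqref{stop} and \eqref{geom},
$$\|Ef\|_{L^s}^s\lc\sum_i\int\min(|F_i|,|G_i|)^sdx
\le\sum_i\int|F_i|^{2l}|G_i|^2dx\lc M .$$

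{\it The case $\ka=2n+2$.} If $|f|\le\one_U$ then $|Ef|\le\alpha=\mu(U)$.
Integrating part (iii) over $0<\la<\alpha$ we obtain, for every
$s>2+\ka=p_*'$,
$$\|Ef\|_{L^s}^s\lc M\alpha^{s-1-\ka}=M\alpha^{s/r}.$$
So $E$ maps $L^{r,1}(\mu)$ to $L^s$ with norm $O(M^{1/s})$.

In all three cases, real interpolation with the trivial bound
$E:L^1(\mu)\to L^\infty$ now gives \eqref{ext} for every $s>p_*'$.
\end{proof}

To prove the proposition we first smooth $\mu$. Since $A,B\ge1$, \eqref{ball}
holds for all radii and \eqref{decay} for all $x\ne0$. For $\delta>0$ let
$R(\delta)=(B/\delta)^{1/b}$. Then
$$|\widehat\mu(x)|\le\delta\quad\text{for }|x|\ge R(\delta),\qquad
AR(\delta)^{d-a}=M\delta^{-\ka}.$$
Fix a Schwartz function $\eta$ with $0\le\widehat\eta\le1$ and $\widehat\eta=1$
on the unit ball. Put
$$\eta^\delta=R(\delta)^d\eta(R(\delta)\,\cdot),\qquad\mu_\delta=\mu*|\eta^\delta|.$$
The ball condition gives $\|\mu_\delta\|_\infty\lc M\delta^{-\ka}$, and hence
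$\|\mu_\delta*|\eta^t|\|_\infty\lc M\max(t,\delta)^{-\ka}$. By Plancherel's
theorem and the Cauchy--Schwarz inequality, for all $t>0$,
\begin{equation}\label{localL2}
\int_{|x|\le R(t)}|\widehat{h\mu_\delta}|^2dx\le\|(h\mu_\delta)*\eta^t\|_2^2
\lc M\max(t,\delta)^{-\ka}\|h\|_{L^2(\mu_\delta)}^2 .
\end{equation}
The Fourier transform of $\mu-\mu*\eta^\delta$ is bounded by $\delta$. As in
Tomas' argument, it follows that for $g_1,g_2\in L^1(\bbR^d)$
\begin{equation}\label{split}
\Big|\int\widehat{g_1}\,\overline{\widehat{g_2}}\,d\mu\Big|
\le\delta\|g_1\|_1\|g_2\|_1+
\|\widehat{g_1}\|_{L^2(\mu_\delta)}\|\widehat{g_2}\|_{L^2(\mu_\delta)} .
\end{equation}

The next lemma is the main point. It says that the weight $|Ef|^{2l}$ has the
effect of lowering $\ka$ by $2l$.

\begin{lemma}\label{key}
Let $l\ge0$ be an integer, $|f|\le\one_U$ and $\alpha=\mu(U)>0$. Then
\begin{equation}\label{keyest}
\int|Ef|^{2l}\,|\widehat{h\mu_\delta}|^2dx\lc M\,\Gamma(\delta)\,
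\|h\|_{L^2(\mu_\delta)}^2
\end{equation}
for all $\delta>0$, where
$$\Gamma(\delta)=\begin{cases}\delta^{2l-\ka}&\text{if }\ka>2l,\\
\log(2+\alpha/\delta)&\text{if }\ka=2l,\\
\alpha^{2l-\ka}&\text{if }1<\ka<2l.\end{cases}$$
\end{lemma}

\begin{proof}
For $l=0$ this is \eqref{localL2} with $t\to0$. Let $l\ge1$ and
$\|h\|_{L^2(\mu_\delta)}=1$. Put $\nu=\one_U\mu$ and $w=|h|\mu_\delta$, and note
that $w\in L^2(\bbR^d)$. By Plancherel's theorem, the left side of
\eqref{keyest} equals $\|(f\mu)^{*l}*(h\mu_\delta)\|_2^2$, which is at most
$$I:=\|\nu^{*l}*w\|_2^2=\int|\widehat\nu|^{2l}|\widehat w|^2dx<\infty .$$
For $t\in2^{\bbZ}\alpha$ let $\Omega_t=\{R(2t)<|x|\le R(t)\}$. On this shell
$|\widehat\mu|\le2t$, and \eqref{localL2} gives
$\int_{\Omega_t}|\widehat w|^2\lc M\max(t,\delta)^{-\ka}$.

If $\ka>2l$, replace every $\nu$ in the convolution by the larger measure $\mu$.
This gives
$$I\le\int|\widehat\mu|^{2l}|\widehat w|^2dx
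\lc M\sum_tt^{2l}\max(t,\delta)^{-\ka}\lc M\delta^{2l-\ka}.$$

If $1<\ka\le2l$, we replace only one of the $2l$ copies of $\nu$:
$$I\le\big\langle\nu^{*l}*w,\ \mu*\nu^{*(l-1)}*w\big\rangle
\le\int|\widehat\nu|^{2l-1}|\widehat\mu|\,|\widehat w|^2dx .$$
On the shells with $t>\alpha$ we use $|\widehat\nu|\le\alpha$. Since $\ka>1$,
they contribute
$$\lc M\alpha^{2l-1}\sum_{t>\alpha}t^{1-\ka}\lc M\alpha^{2l-\ka}.$$
By H\"older's inequality, the remaining shells contribute
$$\lc I^{1-\frac1{2l}}\Big(M\sum_{t\le\alpha}t^{2l}\max(t,\delta)^{-\ka}\Big)^{\frac1{2l}}
\lc I^{1-\frac1{2l}}\big(M\Gamma(\delta)\big)^{\frac1{2l}} .$$
As $I$ is finite and $\alpha^{2l-\ka}\lc\Gamma(\delta)$, we conclude that
$I\lc M\Gamma(\delta)$.
\end{proof}

With $d\om=|Ef|^{2l}dx$, the dual form of \eqref{keyest} is
\begin{equation}\label{keydual}
\|\widehat{g\om}\|_{L^2(\mu_\delta)}^2\lc M\Gamma(\delta)\|g\|_{L^2(\om)}^2,
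\qquad g\in L^1(\om)\cap L^2(\om).
\end{equation}
Combined with \eqref{split}, it shows that if $|g|\le\one_S$ and
$\om(S)<\infty$, then
\begin{equation}\label{setest}
\|\widehat{g\om}\|_{L^2(\mu)}^2\lc\delta\,\om(S)^2+M\Gamma(\delta)\,\om(S).
\end{equation}

\begin{proof}[Proof of Proposition \ref{weighted}]
(i) As in \cite{BS}, we prove a restricted estimate and then use it a second
time to gain off the diagonal. Assume $\|f_1\|_\infty=1$ and put
$\tau=\ka-2n>0$, so that $\ga=2+2\tau$. After replacing $\om$ by $\om/M$, the
estimates \eqref{keydual} and \eqref{setest} with $l=n$ hold with
$\delta^{-\tau}$ in place of $M\Gamma(\delta)$. By duality it suffices to show
that
\begin{equation}\label{lordual}
\|\widehat{g\om}\|_{L^2(\mu)}\lc\|g\|_{L^{\ga',2}(\om)}
\end{equation}
for bounded $g$ with compact support.

Using the decreasing rearrangement, write $g=\sum_{j\in\bbZ}c_jg_j$ with
$|g_j|\le\one_{S_j}$, $\om(S_j)\le2^j$ and
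$$\sum_j\big(c_j2^{j/\ga'}\big)^2\lc\|g\|^2_{L^{\ga',2}(\om)}.$$
Let $\delta_j=2^{-j/(1+\tau)}$, so that
$2^{j/\ga'}=2^j\delta_j^{1/2}=2^{j/2}\delta_j^{-\tau/2}$. From \eqref{setest}
with $\delta=\delta_i$ we get $\|\widehat{g_i\om}\|_{L^2(\mu)}\lc2^{i/\ga'}$.
The same bound holds for all modulations of $g_i$, and $\mu_\delta$ is a
constant multiple of an average of translates of $\mu$. Therefore
$$\|\widehat{g_i\om}\|_{L^2(\mu_\delta)}\lc2^{i/\ga'}\quad\text{for every }\delta>0 .$$
For $i\le j$, insert this bound for $g_i$, and \eqref{keydual} for $g_j$, into
\eqref{split}. The result is
$$\Big|\int\widehat{g_i\om}\,\overline{\widehat{g_j\om}}\,d\mu\Big|
\lc2^{(i+j)/\ga'}\Big(\frac{\delta}{(\delta_i\delta_j)^{1/2}}
+\Big(\frac{\delta_j}{\delta}\Big)^{\tau/2}\Big).$$
With $\delta=\delta_i^{1/4}\delta_j^{3/4}$ the last factor is
$O(2^{-\eps(j-i)})$ for some $\eps=\eps(\tau)>0$. Now \eqref{lordual} follows
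from Schur's test.

(ii) Write $(f_2\mu)*\eta^\delta=h\mu_\delta$. By the Cauchy--Schwarz inequality
$|h|^2\mu_\delta\le(|f_2|^2\mu)*|\eta^\delta|$, so
$\|h\|_{L^2(\mu_\delta)}\lc\|f_2\|_2$. Also $\widehat{h\mu_\delta}=Ef_2$ for
$|x|\le R(\delta)$. Apply Lemma \ref{key} and let $\delta\to0$.

(iii) Let $d\om=|Ef|^\ka dx$, let $S$ be a bounded measurable subset of
$\{|Ef|>\la\}$, and let $g=\one_S\overline{Ef}/|Ef|$. Then
$$\la\,\om(S)\le\int g\,Ef\,d\om=\int f\,\widehat{g\om}\,d\mu
\le\alpha^{1/2}\|\widehat{g\om}\|_{L^2(\mu)} .$$
Square this and apply \eqref{setest} with $2l=\ka$ and $\delta=c\la^2/\alpha$.
If $c$ is small, the term containing $\om(S)^2$ can be absorbed, and we obtain
$$\la^{2+\ka}|S|\le\la^2\om(S)\lc M\alpha\log(2\alpha/\la).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{negsect}

For a finite positive measure $v$, let $\cR_{p,q}(v)$ be the best constant in
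\eqref{restr} with $v$ in place of $\mu$, and put
$$\|v\|_*=\max\Big\{\sup_{\cB}\frac{v(\cB)}{\rad(\cB)^a},\
\sup_x|x|^b|\widehat v(x)|\Big\}.$$
Fix a nonnegative $\psi\in C_c^\infty(\bbR^d)$ with
$\sum_{k\in\bbZ^d}\psi(\cdot+k)=1$, and write $\psi_N=N^d\psi(N\cdot)$. Then
\begin{equation}\label{psi}
\widehat\psi(0)=1,\qquad\widehat\psi(k)=0\quad\text{for }k\in\bbZ^d\setminus\{0\}.
\end{equation}
Choose $c_0>0$ so that $|\widehat\psi(x)|\ge1/2$ for $|x|\le c_0$.

A {\it bump} of mass $\alpha$, width $\ell$ and center $\xi_0$ is the measure
with density $\alpha\psi_{1/\ell}(\cdot-\xi_0)$. An {\it elementary measure} is
a finite sum of bumps with total mass at most $1$. We shall use the
Plancherel--P\'olya inequality: if a complex measure $w$ is supported in a ball
of radius $O(\ell)$ and $1\le s<\infty$, then
\begin{equation}\label{PP}
\ell^{-d}\sum_{k\in\bbZ^d}|\widehat w(k/\ell)|^s\lc\|\widehat w\|_s^s .
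\end{equation}

Below, $P$ is a large prime and $Q=P^d$. How large $P$ must be may depend on all
the data, but implicit constants never depend on the bumps involved. The theorem
rests on the following way of replacing one bump by many narrow ones.

\begin{proposition}\label{replace}
There are constants $C_0>\|\psi\|_*$ and $c_1>0$, depending only on $d,a,b,\psi$,
with the following property. Let $v$ be an elementary measure with
$\|v\|_*<C_0$, and let $u$ be one of its bumps, of mass $\alpha$. For large $P$
put $N=(Q/\alpha)^{1/b}$. Then there is a measure $u_P$ of mass $\alpha$, which
is a sum of $O(N^a)$ bumps of width $1/N$ with centers in $\supp u$, such that:

(i) $\|\widehat{u_P}-\widehat u\|_\infty\to0$ as $P\to\infty$;

(ii) $\|v-u+u_P\|_*<C_0$;

(iii) $\int|\widehat{u_P}-\widehat u|^{2+\ka}dx\ge c_1\alpha$;

(iv) if $u=\psi$, $2n<\ka\le2n+1$ and $p_*<p<\infty$, then
$\cR_{p,1}(u_P)\to\infty$ as $P\to\infty$.
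\end{proposition}

\begin{proof}[Proof of Theorem \ref{sharp}]
For a compactly supported measure, \eqref{restr} persists when $p$ or $q$ is
decreased. It is therefore enough to violate \eqref{restr} for the following
countably many pairs:
\begin{itemize}
\item[(a)] rational $(p,q)$ with $p>1$, $q\ge1$ and $q>p'/(1+\ka)$;
\item[(b)] $(p,1)$ with $p>p_*$ rational;
\item[(c)] $(p_*,1)$, if $\ka$ is an even integer.
\end{itemize}
We first show, for each such pair, that $\cR_{p,q}(v)$ is unbounded over the
elementary measures $v$ that satisfy $\|v\|_*<C_0$ and are supported in a fixed
large ball. A bound $\|v\|_*=O(1)$ suffices, since $v$ can be multiplied by a
small constant.

(a) This is the usual Knapp example, cf.\ \cite{HL,FHR}. For large $N$ let
$m=\lceil N^{(a-b)/d}\rceil$ and
$$v=N^{-b}m^{-d}\sum_{k\in\bbZ^d}\psi(k/m)\,\psi_N(\cdot-k/m).$$
The total mass is $N^{-b}$, and by Poisson summation
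$$\widehat v(x)=N^{-b}\widehat\psi(x/N)\sum_k\widehat\psi(x-mk).$$
The bumps have mass $O(N^{-a})$ and $1/m$-separated centers. Hence
$\|v\|_*=O(1)$. By \eqref{psi} and \eqref{PP},
$\|\widehat v\|_{p'}\gc N^{-b}(N/m)^{d/p'}$. Testing the dual form of
\eqref{restr} on the constant function gives
$$\cR_{p,q}(v)\gc N^{b(\frac{1+\ka}{p'}-\frac1q)}\to\infty .$$

(b) If $\ka\le2n+1$, apply parts (ii) and (iv) of the proposition with
$v=u=\psi$. If $\ka>2n+1$, do the same with $a$ replaced by $d-(2n+1)b>a$. This
changes $\ka$ to $2n+1$, leaves $p_*$ unchanged, and strengthens the ball
condition.

(c) Let $s=2+\ka=p_*'$. Since $\widehat v\in L^s$, parts (i) and (iii) imply
$$\liminf_{P\to\infty}\|\widehat v-\widehat u+\widehat{u_P}\|_s^s
\ge\|\widehat v\|_s^s+c_1\alpha ;$$
to see this, integrate separately over a large ball and its complement. By a
{\it round} we mean the replacement, one after another, of all the bumps of an
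elementary measure. Start with $v=\psi$. If the primes are large enough, each
round increases $\|\widehat v\|_s^s$ by at least $c_1/2$, while the mass remains
$1$, the support stays in a fixed ball, and $\|v\|_*<C_0$. It remains to note
that $\cR_{p_*,1}(v)\ge\|\widehat v\|_s$.

\smallskip

Next we make these examples singular. Suppose that $v$ is as above and
$\cR_{p,q}(v)>\Lambda$. Perform infinitely many rounds on $v$. Choose the primes
so large that the $i$th replacement changes the Fourier transform by at most
$\eps2^{-i}$, and so that its parameter $N_i$ satisfies $N_1\ge2$ and
$N_{i+1}\ge2N_i$. The measures stay in a fixed ball and converge weakly to a
measure $v_\infty$ with $\|v_\infty\|_*\le C_0$. For a fixed Schwartz function
$f$, the integral $\int|\widehat f|^qdv$ is weakly continuous in $v$. Hence
$\cR_{p,q}(v_\infty)>\Lambda$ if $\eps$ is small.

Let $J$ be the set of indices belonging to one round. Then $\supp v_\infty$ is
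covered by the union, over $i\in J$, of $O(N_i^a)$ balls of radius $O(1/N_i)$.
For each $\beta>0$ the sum $\sum_{i\in J}N_i^{-\beta}$ tends to $0$ as the rounds
proceed. So $\supp v_\infty$ has Hausdorff dimension at most $a$.

Finally, list the pairs in (a)--(c) as $(p_j,q_j)$, $j\ge1$, with each pair
occurring infinitely often. Let $\mu_j$ be $2^{-j(1+a)}$ times the image, under
$\xi\mapsto2^{-j}\xi$, of a measure $v_\infty$ for the pair $(p_j,q_j)$. Then
$\|\mu_j\|_*\le2^{-j}C_0$. Rescaling changes $\cR_{p_j,q_j}$ by a factor that
does not depend on $\Lambda$, so we can arrange that
$\cR_{p_j,q_j}(\mu_j)\ge j$. Let $\mu$ be $\sum_j\mu_j$, normalized to have mass
$1$. It satisfies \eqref{ball} and \eqref{decay}, and \eqref{restr} fails for
every listed pair. Its support is the compact set
$\{0\}\cup\bigcup_j\supp\mu_j$. This set has dimension at most $a$, and by
\eqref{ball} exactly $a$.
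\end{proof}

The measures $u_P$ are built from the following discrete measure. Fix an integer
$D\ge\ka+4$.

\begin{lemma}\label{digits}
For every large prime $P$ there is a probability measure $\sigma$ on $\bbR^d$,
consisting of $O(Q^2)$ atoms in a ball of radius $O(1)$, such that:

(i) every ball of radius $P^{-2}$ has $\sigma$-measure $O(Q^{-2})$;

(ii) $|\widehat\sigma(k)|\lc Q^{-1}$ for $k\in\bbZ^d\setminus P^D\bbZ^d$;

(iii) if $2n<\ka\le2n+1$, then for fixed $c>0$ and $1\le s<\infty$, and large $P$,
$$\sup_{|h|\le1}\ \sum_{k\in\bbZ^d,\ |k|\le cP^{2+\ka}}|\widehat{h\sigma}(k)|^s
\gc Q^{\ka-n+1-s/2}.$$
\end{lemma}

\begin{proof}
Let $\bbF$ be the field with $Q$ elements and $\chi$ its quadratic character,
with $\chi(0)=0$. Define functions $\varpi$ and $\varpi_\chi$ on $\bbF^D$ as
follows. At the points
$$(t,tz,\dots,tz^{D-1}),\qquad t\in\bbF\setminus\{0\},\ z\in\bbF,$$
they take the values $1/(Q(Q-1))$ and $\chi(t)/(Q(Q-1))$, respectively, and
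elsewhere they vanish. A point of their support is determined by its first two
coordinates.

We write $y=(y_0,\dots,y_{D-1})$ and $\bk=(k_0,\dots,k_{D-1})$ for elements of
$(\bbZ^d)^D$. Reduce each $y_i$ modulo $P$ and regard it as an element of $\bbF$
by means of a basis over $\bbF_P$. Do the same for each $k_i$, using the dual
basis for the trace form, so that $\mathrm{Tr}(k_iy_i)\equiv k_i\cdot y_i$
modulo $P$. Then $\varpi$ and $\varpi_\chi$ are $P$-periodic functions of $y$,
and $\bk$ determines a polynomial $W_\bk(z)=\sum_ik_iz^i$ over $\bbF$. Put
$$\widehat\varpi(\bk)=\sum_{y\bmod P}\varpi(y)e^{-2\pi i\bk\cdot y/P},$$
and define $\widehat{\varpi_\chi}$ in the same way. Summing first in $t$, and
recalling that the Gauss sum has modulus $Q^{1/2}$, we find
$$\widehat\varpi(\bk)=\frac{\#\{z:W_\bk(z)=0\}-1}{Q-1},\qquad
|\widehat{\varpi_\chi}(\bk)|=\frac{Q^{1/2}}{Q(Q-1)}
\Big|\sum_{z\in\bbF}\chi(W_\bk(z))\Big| .$$
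Consequently
\begin{align}
|\widehat\varpi(\bk)|&\lc Q^{-1}&&\text{if }\bk\not\equiv0\pmod P,\label{ffdecay}\\
|\widehat{\varpi_\chi}(\bk)|&\gc Q^{-1/2}&&\text{if $W_\bk$ is a nonzero
multiple of a square}.\label{fflarge}
\end{align}

We transfer this to $\bbR^d$ by using the $y_i$ as digits. Let
$\Psi=\psi\otimes\dots\otimes\psi$ on $(\bbR^d)^D$, and set
$$\Xi(y)=\sum_{i=0}^{D-1}P^{-i-1}y_i,\qquad
\sigma=\sum_{y\in(\bbZ^d)^D}\varpi(y)\Psi(y/P)\,\delta_{\Xi(y)} .$$
The integer translates of $\Psi$ sum to $1$, so $\sigma$ is a probability
measure. Only $O(Q^2)$ points $y$ contribute, and they satisfy $|y|\lc P$.

(i) We have $\Xi(y)=P^{-2}(Py_0+y_1)+O(P^{-2})$. So if $\Xi(y)$ lies in a given
ball of radius $P^{-2}$, there are $O(1)$ choices for $(y_0,y_1)$. Each choice
determines $y$ modulo $P$, and thus leaves $O(1)$ choices for $y$.

(ii) Let $w=(k,k/P,\dots,k/P^{D-1})$, so that $k\cdot\Xi(y)=w\cdot y/P$. Fourier
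inversion modulo $P$ and Poisson summation give
$$\widehat\sigma(k)=\sum_{\bk\in(\bbZ^d)^D}\widehat\varpi(\bk)\,\widehat\Psi(w-\bk).$$
By \eqref{ffdecay}, the terms with $\bk\not\equiv0$ contribute $O(Q^{-1})$.
Since $k\notin P^D\bbZ^d$, one of the components $k/P^i$ of $w$ belongs to
$\bbZ^d\setminus P\bbZ^d$. By \eqref{psi}, all terms with $\bk\equiv0$ therefore
vanish.

(iii) Let $K$ be the set of all $k=\sum_{i=0}^{2n+2}k_iP^i$, with digits
$k_i\in\{0,\dots,P-1\}^d$, such that
$$0<|k_{2n+2}|\le\tfrac c2P^{\ka-2n}$$
and such that $W_\bk$ is $k_{2n+2}$ times the square of a monic polynomial of
degree $n+1$. Here $\bk=\bk(k)$ is the vector of digits of $k$, completed by
zeros. For large $P$, every $k\in K$ satisfies $|k|\le cP^{2+\ka}$. As
$0<\ka-2n\le1$, there are $\gc Q^{\ka-2n}$ choices for the leading digit, and
for each of them there are $Q^{n+1}$ distinct squares. So
$\#K\gc Q^{\ka-n+1}$, and \eqref{fflarge} gives
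\begin{equation}\label{count}
\sum_{k\in K}|\widehat{\varpi_\chi}(\bk(k))|^s\gc Q^{\ka-n+1-s/2}.
\end{equation}

For $k\in K$ we have $w\equiv\bk(k)+\theta(k)$ modulo $P$, with
$\theta(k)\in[0,1)^{dD}$. Expanding an exponential in its Taylor series, we get
\begin{align*}
\widehat{\varpi_\chi}(\bk(k))
&=\sum_y\varpi_\chi(y)\Psi(y/P)\,e^{-2\pi ik\cdot\Xi(y)}e^{2\pi i\theta(k)\cdot y/P}\\
&=\sum_{\beta}\frac{(2\pi i\theta(k))^\beta}{\beta!}\,\widehat{\sigma_\beta}(k),
\end{align*}
where $\beta$ runs over all multi-indices and
$$\sigma_\beta=\sum_y\varpi_\chi(y)\Psi(y/P)(y/P)^\beta\,\delta_{\Xi(y)}.$$
Since $|\sigma_\beta|\le C^{|\beta|}\sigma$, Minkowski's inequality shows that
the left side of \eqref{count} is at most a constant times the supremum in (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{replace}]
After a translation we may assume $u=\alpha\psi_{1/\ell}$. Set
$$m=\big\lceil(\alpha N^aQ^{-2})^{1/d}\big\rceil,\qquad R=\ell N/m .$$
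Because $a\ge2b$, we have $\alpha N^aQ^{-2}\ge\alpha^{-1}\ge1$. Hence
\begin{equation}\label{param}
m^d\approx\alpha N^aQ^{-2},\qquad R^d\approx\ell^d\alpha^{-1-\ka}Q^{2+\ka}.
\end{equation}
In particular $R/P^2\to\infty$, and $R\le P^{D-1}$ for large $P$.

Let $\nu$ be $(\ell/m)^d$ times the sum, over $k\in\bbZ^d$, of the images of
$\sigma$ under the maps $\xi\mapsto\ell(\xi+k)/m$. This periodic measure has the
Fourier series $\sum_k\widehat\sigma(k)e^{2\pi imk\cdot\xi/\ell}$. We define
$$u_P=(u\nu)*\psi_N .$$
It is a sum of $O(m^dQ^2)=O(N^a)$ bumps of width $1/N$ with centers in
$\supp u$, and
\begin{equation}\label{uPhat}
\widehat{u_P}(x)=\alpha\,\widehat\psi(x/N)\sum_{k\in\bbZ^d}\widehat\sigma(k)\,
\widehat\psi(\ell x-mk).
\end{equation}
By \eqref{psi},
\begin{equation}\label{samples}
\widehat{u_P}(mk/\ell)=\alpha\,\widehat\psi(k/R)\,\widehat\sigma(k),\qquad k\in\bbZ^d.
\end{equation}
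Taking $k=0$ we see that $u_P$ has mass $\alpha$.

We claim that, for large $P$ and some $C_1\ge1$ independent of $u$,
\begin{align}
u_P(\cB)&\le C_1\big(\|u\|_\infty\rho^d+\rho^a\big),\qquad\rho=\rad(\cB),\label{uball}\\
\big|\widehat{u_P}(x)-\widehat u(x)\widehat\psi(x/N)\big|&\le C_1(N+|x|)^{-b}.\label{udecay}
\end{align}

For \eqref{uball}, let $\rho_P=\ell/(mP^2)$. By Lemma \ref{digits}(i), balls of
radius $\rho\ge\rho_P$ have $\nu$-measure $O(\rho^d)$. By \eqref{param},
$\|u\|_\infty\rho_P^d\approx N^{-a}$. So every ball of radius $\rho$ has measure
$O(\|u\|_\infty\rho^d+N^{-a})$ with respect to $u\nu$, and hence with respect to
$u_P$. This proves \eqref{uball} for $\rho\ge1/N$. Since
$N\rho_P=R/P^2\to\infty$, we also have $\|u_P\|_\infty\lc N^{d-a}$, which gives
\eqref{uball} for $\rho\le1/N$.

For \eqref{udecay} we must show that the terms $k\neq0$ in \eqref{uPhat}
contribute
$$O\big(\alpha Q^{-1}(1+|x|/N)^{-b}\big)=O\big((N+|x|)^{-b}\big).$$
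For the terms with $k\notin P^D\bbZ^d$ this follows from Lemma \ref{digits}(ii).
The other nonzero $k$ satisfy $m|k|\ge P\ell N$. If $|x|\le PN/2$, then
$|\ell x-mk|\ge|k|/2$ for these $k$, so the sum of $|\widehat\psi(\ell x-mk)|$
over them is $O(P^{-d})$. If $|x|>PN/2$, we use instead that
$|\widehat\psi(x/N)|\lc P^{-d}(1+|x|/N)^{-b}$. As $P^{-d}=Q^{-1}$, the claim
follows.

\smallskip

(i) This is immediate from \eqref{udecay}. It also shows that $u_P\to u$ weakly.

(ii) Let $C_0=\max(C_1,\|\psi\|_*)+1$ and $v_P=v-u+u_P$. The measures $v$ and
$u$ have smooth, compactly supported densities. So by \eqref{uball} and
\eqref{udecay} there is $\rho_0>0$, independent of $P$, such that
\begin{align*}
v_P(\cB)&\le(C_1+\tfrac12)\rho^a&&\text{if }\rho=\rad(\cB)\le\rho_0,\\
|\widehat{v_P}(x)|&\le(C_1+\tfrac12)|x|^{-b}&&\text{if }|x|\ge1/\rho_0 .
\end{align*}
The first bound also holds for $\rho\ge1$, since the mass is at most $1$. For
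$|x|\le1/\rho_0$ we have $\widehat{v_P}\to\widehat v$ uniformly. Moreover
$v_P(\cB)\to v(\cB)$ uniformly over all balls with $\rho_0\le\rho\le1$, because
$v_P\to v$ weakly and $v$ has a bounded density. Therefore
$$\limsup_{P\to\infty}\|v_P\|_*\le\max\big(\|v\|_*,\,C_1+\tfrac12\big)<C_0 .$$

(iii) Let $\mathcal K\ge0$ be a Fej\'er kernel on $\bbR^d/\bbZ^d$ with
$\mathcal K(0)\gc R^d$, whose Fourier coefficients lie in $[0,1]$ and vanish for
$|k|>c_0R$. Since $\sigma$ is a probability measure with $O(Q^2)$ atoms,
$$\sum_{|k|\le c_0R}|\widehat\sigma(k)|^2\ge\iint\mathcal K(\xi-\xi')\,d\sigma(\xi)\,d\sigma(\xi')
\ge\mathcal K(0)\sum_\xi\sigma(\{\xi\})^2\gc R^dQ^{-2}.$$
The right side tends to infinity, so the term $k=0$ may be dropped. Let
$s=2+\ka$, and note that $\widehat u(mk/\ell)=0$ for $k\ne0$. By \eqref{PP},
\eqref{samples}, H\"older's inequality and \eqref{param},
$$\|\widehat{u_P}-\widehat u\|_s^s
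\gc\ell^{-d}\alpha^s\sum_{0<|k|\le c_0R}|\widehat\sigma(k)|^s
\gc\ell^{-d}\alpha^sR^dQ^{-s}\approx\alpha .$$

(iv) Now $\alpha=\ell=1$ and $R\approx P^{2+\ka}$. Given $|h|\le1$, repeat the
construction of $u_P$ with $h\sigma$ in place of $\sigma$. The result is a
measure $fu_P$ with $|f|\le1$, and as in \eqref{samples}
$$\widehat{fu_P}(mk)=\widehat\psi(k/R)\,\widehat{h\sigma}(k).$$
By duality, $\|\widehat{fu_P}\|_{p'}\le\cR_{p,1}(u_P)$. Thus \eqref{PP} and
Lemma \ref{digits}(iii) give
$$\cR_{p,1}(u_P)^{p'}\gc Q^{\ka-n+1-p'/2}=Q^{(p_*'-p')/2},$$
which tends to infinity because $p>p_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} J.-G. Bak and A. Seeger, {\it Extensions of the Stein--Tomas
theorem}, Math. Res. Lett. {\bf 18} (2011), 767--781.

\bibitem{bo} J. Bourgain, {\it Besicovitch type maximal operators and
applications to Fourier analysis}, Geom. Funct. Anal. {\bf 1} (1991), 147--187.

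\bibitem{CFO1} M. Carnovale, J. M. Fraser and A. E. de Orellana, {\it $L^2$
restriction estimates from the Fourier spectrum}, arXiv:2412.14896.

\bibitem{CFO2} M. Carnovale, J. M. Fraser and A. E. de Orellana, {\it Fourier
restriction estimates based on $L^q$-dimensions: beyond Stein--Tomas},
arXiv:2606.07143.

\bibitem{chen1} X. Chen, {\it A Fourier restriction theorem based on convolution
powers}, Proc. Amer. Math. Soc. {\bf 142} (2014), 3897--3901.

\bibitem{chen2} X. Chen, {\it Sets of Salem type and sharpness of the
$L^2$-Fourier restriction theorem}, Trans. Amer. Math. Soc. {\bf 368} (2016),
1959--1977.

\bibitem{CS} X. Chen and A. Seeger, {\it Convolution powers of Salem measures
with applications}, arXiv:1509.00460.

\bibitem{dob} N. P. Dobronravov, {\it A measure with small support and
$p$-summable Fourier transform}, arXiv:2412.07314.

\bibitem{feff} C. Fefferman, {\it Inequalities for strongly singular convolution
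operators}, Acta Math. {\bf 124} (1970), 9--36.

\bibitem{FHR} R. Fraser, K. Hambrook and D. Ryou, {\it Sharpness of the
Mockenhaupt--Mitsis--Bak--Seeger Fourier restriction theorem in all dimensions},
arXiv:2505.19526.

\bibitem{HL} K. Hambrook and I. {\L}aba, {\it On the sharpness of Mockenhaupt's
restriction theorem}, Geom. Funct. Anal. {\bf 23} (2013), 1262--1277.

\bibitem{LW} I. {\L}aba and H. Wang, {\it Decoupling and near-optimal
restriction estimates for Cantor sets}, arXiv:1607.08302.

\bibitem{LSX} C.-K. Lai, R. Shi and Y.-H. Xie, {\it A new type of deterministic
Salem sets and its spectrality}, arXiv:2609.22772.

\bibitem{li} J. Li, {\it Fourier restriction beyond dimension data: a multiscale
moment criterion}, arXiv:2610.11227.

\bibitem{mitsis} T. Mitsis, {\it A Stein--Tomas restriction theorem for general
measures}, Publ. Math. Debrecen {\bf 60} (2002), 89--99.

\bibitem{mock} G. Mockenhaupt, {\it Salem sets and restriction properties of
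Fourier transforms}, Geom. Funct. Anal. {\bf 10} (2000), 1579--1587.

\bibitem{MT} G. Mockenhaupt and T. Tao, {\it Restriction and Kakeya phenomena
for finite fields}, Duke Math. J. {\bf 121} (2004), 35--74.

\bibitem{tomas} P. A. Tomas, {\it A restriction theorem for the Fourier
transform}, Bull. Amer. Math. Soc. {\bf 81} (1975), 477--478.

\bibitem{zyg} A. Zygmund, {\it On Fourier coefficients and transforms of
functions of two variables}, Studia Math. {\bf 50} (1974), 189--201.

\end{thebibliography}

\end{document}
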